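\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{\textbf{Free boundary regularity in the one-phase problem for fractional $p$-Laplacian-type operators}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish regularity of the free boundary for nonnegative minimizers of
\[
\iint|u(x)-u(y)|^pK(x-y)\,dx\,dy+|\{u>0\}|
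\]
for all $0<s<1$ and $1<p<\infty$. The kernel is $|z|^{-n-sp}$ or, more generally, any positive even $C^2$ kernel with the same homogeneity. The free boundary has locally finite $\cH^{n-1}$ measure and is $C^{1,\alpha}$ outside a closed set of zero $\cH^{n-2}$ measure. In the plane it is $C^{1,\alpha}$ everywhere. Flat points are treated by a blow-up argument resting on a Hopf lemma and a Liouville theorem for a degenerate nonlocal Neumann problem in a half-space. The singular set is estimated by a second variation inequality, without any monotonicity formula.
\end{abstract}

\section{Introduction}
\subsection{The nonlocal one-phase problem}
Let $\Omega\subset\R^n$ be bounded and open, and
\[
n\ge2,\qquad 0<s<1,\qquad 1<p<\infty.
\]
Let $K\in C^2(\R^n\setminus\{0\})$ be positive, even, and homogeneous of degree $-n-sp$. We study the functional
\[
\cJ(u;\Omega)=\iint_{\R^{2n}\setminus(\Omega^c\times\Omega^c)}|u(x)-u(y)|^pK(x-y)\,dx\,dy+|\{u>0\}\cap\Omega|.
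\]
A \emph{minimizer in $\Omega$} is a function $u:\R^n\to[0,\infty)$ such that $\cJ(u;\Omega)<\infty$ and $\cJ(u;\Omega)\le\cJ(v;\Omega)$ whenever $v=u$ in $\Omega^c$. Minimizers are continuous in $\Omega$ and solve
\[
\cL u(x):=\operatorname{P.V.}\int_{\R^n}|u(x)-u(y)|^{p-2}(u(x)-u(y))K(x-y)\,dy=0
\]
weakly in $\{u>0\}\cap\Omega$. For $K(z)=|z|^{-n-sp}$, $\cL$ is the fractional $p$-Laplacian. We write
\[
\Gamma(u)=\partial\{u>0\}\cap\Omega,\qquad d(x)=\operatorname{dist}(x,\Gamma(u)).
\]
The free boundary condition involves the positive, even, one-homogeneous $C^1$ function
\begin{equation}\label{eq:F}
F(\xi)=\Big(c_*\int_{\{|z\cdot\xi|>1\}}K(z)\,dz\Big)^{1/(sp)},\qquad \xi\ne0,
\end{equation}
where $c_*=c_*(s,p)>0$ is defined in Appendix~\ref{app:half}. Our main result is the following.

\begin{Theorem}\label{thm:main}
There exist $\alpha\in(0,1)$ and $C>0$, depending only on $n,s,p,K$, with the following property. For every minimizer $u$ in $\Omega$ there is a relatively closed set $\Sigma\subset\Gamma(u)$ such that:
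\begin{enumerate}
\item[(i)] Near each $z\in\Gamma(u)\setminus\Sigma$, the set $\{u>0\}$ is the region on one side of a $C^{1,\alpha}$ graph. If $\nu$ is its unit normal at $z$, then $u(x)/d(x)^s\to F(\nu)^{-s}$ as $x\to z$ in $\{u>0\}$.
\item[(ii)] $\cH^{n-2}(\Sigma)=0$. In particular, $\Sigma=\emptyset$ when $n=2$.
\item[(iii)] $\cH^{n-1}(\Gamma(u)\cap B_r(z))\le Cr^{n-1}$ whenever $z\in\Gamma(u)$ and $B_{16r}(z)\subset\Omega$.
\end{enumerate}
\end{Theorem}

The exponent $\alpha$ comes from compactness and is not explicit. We do not address higher regularity or the sharpness of (ii).

\subsection{Flat free boundaries}
For $z\in\Gamma(u)$, let $\beta(z,r)$ be the least $\e\ge0$ for which there is $\xi$ with $F(\xi)=1$ and
\begin{equation}\label{eq:flat}
\big(\xi\cdot(x-z)-\e r\big)_+\le u(x)^{1/s}\le\big(\xi\cdot(x-z)+\e r\big)_+\quad\text{in }B_r(z).
\end{equation}
Theorem~\ref{thm:main} is deduced from the next statement.

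\begin{Theorem}\label{thm:flat}
There exist $\e_0,\alpha,C>0$, depending only on $n,s,p,K$, with the following property. Let $u$ be a minimizer in $B_2$ with $0\in\Gamma(u)$ and $\beta(0,2)\le\e_0$. Then, in $B_{1/2}$, the set $\{u>0\}$ is the region on one side of a graph with $C^{1,\alpha}$ norm at most $C$. For each $z\in\Gamma(u)\cap B_1$ there is $\xi(z)$ with $F(\xi(z))=1$ such that, for $|y|<1$,
\begin{equation}\label{eq:expansion}
\big(\xi(z)\cdot y-C|y|^{1+\alpha}\big)_+\le u(z+y)^{1/s}\le\big(\xi(z)\cdot y+C|y|^{1+\alpha}\big)_+.
\end{equation}
\end{Theorem}

Two difficulties arise for $p\ne2$. The linearization of $\cL$ at $(x_n)_+^s$ has a kernel that vanishes or blows up on $\{y_n=x_n\}$. Moreover, its interior order is $2-p(1-s)$, which can be zero or negative. The usual H\"older estimates for the linearized equation are therefore unavailable as a source of compactness.

\subsection{Related work}
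The local problem was introduced by Alt and Caffarelli \cite{AC}. Danielli and Petrosyan \cite{DP} treated the $p$-Laplacian and proved regularity outside an $\cH^{n-1}$-null set.

For the fractional Laplacian, the theory begins with Caffarelli, Roquejoffre, and Sire \cite{CRS}. Flat free boundaries were shown to be $C^{1,\alpha}$ in \cite{DR,DSS}, and they are in fact smooth; see \cite{Lyu}. By \cite{DS,EKPSS}, the free boundary has locally finite measure and the singular set has dimension at most $n-3$. These works use the extension to $\R^{n+1}_+$ and, for the singular set, a monotonicity formula. For this one operator they are stronger than Theorem~\ref{thm:main}.

The closest earlier work is that of Ros-Oton and Weidner \cite{RW}, on $p=2$ with general homogeneous kernels. They prove that flat free boundaries are $C^{1,\alpha}$, that regular points form an open dense subset of the free boundary, and that there are no singular points in the plane. For such kernels and $n\ge3$, parts (ii) and (iii) of Theorem~\ref{thm:main} appear to be new even when $p=2$.

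For $p\ne2$, Cozzi \cite{Cozzi} proved H\"older and Harnack estimates for minimizers. We know of no earlier regularity result for the free boundary. The boundary behavior of solutions in a \emph{prescribed} regular or flat domain is studied in \cite{IMS16,IMS20,IM24,Nystrom,Ortega}.

\subsection{Outline of the proof}
We follow the scheme that Huo, Jin, and Xiong \cite{HJX} used for the fractional porous medium equation, which has its roots in \cite{RS}. One subtracts an explicit solution, rescales the error while keeping its tail under control, and arrives at a degenerate problem in a half-space. A Hopf lemma and a Liouville theorem then identify the limit. In our setting the boundary is unknown, the error is measured in the variable $u^{1/s}$, and the limit satisfies a Neumann condition. The linearization of the free boundary condition is in the spirit of De Silva \cite{DeSilva}. The use of flatness at all intermediate scales is as in \cite{CRSavin}.

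To obtain compactness, we keep track of both the half-relaxed limits \cite{BP} and the weak limit of the errors. The nonlocal terms see only the weak limit. It therefore cancels when we subtract the inequalities for the upper and lower limits, and this forces those limits to agree, whatever the order of the operator.

For the singular set, we compare $u$ with its translates, as in Savin--Valdinoci \cite{SV} and Cinti--Serra--Valdinoci \cite{CSV}. Every nonflat ball of radius $r$ uses an amount $cr^{n-2}$ of the second variation, and these amounts can be added over locations and scales. The resulting bound is analogous to that of \cite{SSA} for elliptic parametric integrals.

Section~\ref{sec:min} collects the properties of minimizers, with two proofs deferred to Appendix~\ref{app}. Section~\ref{sec:lin} treats the linearized problem. Theorem~\ref{thm:flat} is proved in Section~\ref{sec:flat}, and Theorem~\ref{thm:main} in Section~\ref{sec:sing}.

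\section{Minimizers and blow-up limits}\label{sec:min}
\subsection{Notation and basic estimates}
Constants depend only on $n,s,p,K$ unless the context indicates otherwise. We write
\[
J(t)=|t|^{p-2}t,\qquad \delta u=u(x)-u(y),\qquad d\mu=K(x-y)\,dx\,dy,
\]
\[
U_\xi(x)=(\xi\cdot x)_+^s,\qquad u_{z,r}(x)=r^{-s}u(z+rx).
\]
The rescaling $u\mapsto u_{z,r}$ preserves minimality. For compactly supported perturbations $v$ of $u$, set
\[
\cJ[v,u]=\iint\big(|\delta v|^p-|\delta u|^p\big)\,d\mu+\int\big(1_{\{v>0\}}-1_{\{u>0\}}\big)\,dx.
\]
For any two functions $u,w$, direct integration gives
\begin{equation}\label{eq:lattice}
|\delta u|^p+|\delta w|^p-|\delta(u\vee w)|^p-|\delta(u\wedge w)|^p=g(x,y)+g(y,x),
\end{equation}
where
\begin{equation}\label{eq:g}
g(x,y)=p(p-1)\int_0^{(w-u)_+(x)}\!\!\int_0^{(w-u)_-(y)}|u(x)-u(y)+a+b|^{p-2}\,db\,da\ge0.
\end{equation}

We use three known results. The first follows, by covering, from the estimates for minimizers with bounded potentials in \cite[Section~2]{Cozzi}.

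\begin{Theorem}[H\"older and Harnack estimates]\label{thm:cozzi}
Let $u$ be a minimizer in $B_8$. Then $u$ is continuous in $B_8$ and, for some $\alpha_0>0$,
\[
\sup_{B_4}u\le C\big(1+\inf_{B_4}u\big),\qquad
[u]_{C^{\alpha_0}(B_2)}\le C\Big(1+\sup_{B_4}u+\Big(\int_{B_4^c}u^{p-1}K\Big)^{\frac1{p-1}}\Big).
\]
\end{Theorem}

The second is contained in \cite[Theorem~1.2]{KKL}.

\begin{Theorem}[Weak solutions are viscosity solutions]\label{thm:kkl}
Let $u\in W^{s,p}_{loc}(D)\cap C(D)$ satisfy $\int|u|^{p-1}(1+|y|)^{-n-sp}<\infty$ and $\iint J(\delta u)\,\delta\zeta\,d\mu=0$ for all $\zeta\in C_c^\infty(D)$. Let $\psi\in C^2$ touch $u$ from above at $x\in D$. Assume that $\nabla\psi(x)\ne0$, or that $\psi=u(x)+|\cdot-x|^q$ with $q>\max\{2,sp/(p-1)\}$. For small $\rho$, let $w=\psi$ in $B_\rho(x)$ and $w=u$ elsewhere. Then $\cL w(x)\le0$. The symmetric statement holds for contact from below.
\end{Theorem}

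The third is that $t_+^s$ solves the one-dimensional fractional $p$-Laplace equation in $(0,\infty)$, pointwise and weakly \cite[Section~3]{IMS16}. In polar coordinates it gives, for every nonconstant affine function $L$,
\begin{equation}\label{eq:half}
\cL(L_+^s)=0\quad\text{in }\{L>0\}.
\end{equation}

\begin{Lemma}[Tail and energy bounds]\label{lem:tail}
If $u$ is a minimizer in $B_8$ and $u(0)\le M$, then
\begin{equation}\label{eq:bounds}
\sup_{B_4}u+\int_{B_4^c}u^{p-1}K\,dy+\iint_{B_3\times B_3}|\delta u|^p\,d\mu\le C(M).
\end{equation}
\end{Lemma}
\begin{proof}
By Theorem~\ref{thm:cozzi}, $N=1+\sup_{B_4}u\le C(M)$. Take $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ in $B_1$, and set $v=u\vee2N\chi$. By \eqref{eq:lattice}, $|\delta v|^p-|\delta u|^p\le(2N)^p|\delta\chi|^p$. If $x\in B_1$ and $u(y)\ge4N$, then
\[
|\delta v|^p-|\delta u|^p\le(u(y)-2N)^p-(u(y)-N)^p\le-c\,u(y)^{p-1}.
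\]
The tail bound follows from $\cJ[v,u]\ge0$.

Next take $\chi\in C_c^\infty(B_{7/2})$ with $0\le\chi\le1$ and $\chi=1$ in $B_3$. Set $v=u\wedge N(1-\chi)$ in $B_4$ and $v=u$ elsewhere. The quantity $|\delta v|^p-|\delta u|^p$ equals $-|\delta u|^p$ on $B_3\times B_3$. It is at most $N^p|\delta\chi|^p$ on $B_4\times B_4$, and at most $C(1+u(y)^{p-1})1_{B_{7/2}}(x)$ on $B_4\times B_4^c$. Minimality gives the energy bound.
\end{proof}

By scaling, a minimizer in $B_{2R}$ with $u(0)\le MR^s$ satisfies
\begin{equation}\label{eq:growth}
\sup_{B_R}u\le C(M)R^s,\qquad\int_{B_R^c}u^{p-1}K\,dy\le C(M)R^{-s}.
\end{equation}

\begin{Lemma}[Domain variations]\label{lem:var}
Let $u\ge0$ satisfy \eqref{eq:bounds}, in any dimension $n\ge1$. For $X\in C_c^\infty(B_2;\R^n)$, set $\Phi_t=\mathrm{id}+tX$ and $u^t=u\circ\Phi_t^{-1}$. Then both terms of $\cJ[u^t,u]$ are $C^2$ functions of $t$ near $0$, with second derivatives bounded by $C(M,X)$.
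\end{Lemma}
\begin{proof}
Let $K_t=K(\Phi_tx-\Phi_ty)\det D\Phi_t(x)\det D\Phi_t(y)$. Then $|\partial_t^iK_t|\le CK_0$ for $i\le2$. Also $\int_{B_2}(K_t-K_0)\,dx=0$ for $|y|\ge3$. A change of variables gives
\begin{align*}
\cJ[u^t,u]={}&\iint_{B_3\times B_3}|\delta u|^p(K_t-K_0)+2\int_{B_3^c}\int_{B_2}\big(|\delta u|^p-u(y)^p\big)(K_t-K_0)\,dx\,dy\\
&+\int_{\{u>0\}}(\det D\Phi_t-1).
\end{align*}
In the second integral, $\big||\delta u|^p-u(y)^p\big|\le C(1+u(y)^{p-1})$. We may thus differentiate twice under the integral signs.
\end{proof}

\subsection{Compactness and nondegeneracy}
Let $\cG$ be the set of locally uniform limits on $\R^n$ of sequences $u_j$, where $u_j$ is a minimizer in $B_{R_j}$ and $R_j\to\infty$. By Theorem~\ref{thm:cozzi} and \eqref{eq:growth}, such a sequence has a convergent subsequence as soon as it is bounded at one point. By a diagonal argument, sequences in $\cG$ have the same property, with limits in $\cG$. The class $\cG$ is invariant under $u\mapsto u_{z,r}$, and its elements satisfy \eqref{eq:growth}.

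\begin{Lemma}\label{lem:comp}
Every $u\in\cG$ belongs to $W^{s,p}_{loc}(\R^n)$. It satisfies $\cJ[v,u]\ge0$ whenever $v-u\in W^{s,p}\cap L^\infty$ has compact support.
\end{Lemma}

The proof is in Appendix~\ref{app:comp}. In particular, Theorem~\ref{thm:kkl} applies in the positivity set of any minimizer and of any element of $\cG$.

\begin{Lemma}[Nondegeneracy]\label{lem:nondeg}
If $u$ is a minimizer in $B_r(z)$ and $z\in\overline{\{u>0\}}$, then $\sup_{B_r(z)}u\ge cr^s$. The same holds for $u\in\cG$.
\end{Lemma}
\begin{proof}
We claim that there is $R_0$ such that every minimizer in $B_{R_0}$ with $u(0)=1$ exceeds $2$ somewhere in $B_{R_0/2}$. Otherwise $\cG$ contains a bounded nonzero function. Taking a limit of its translates, we find $v\in\cG$ with $v(0)=\sup v>0$. Apply Theorem~\ref{thm:kkl} with $\psi=v(0)+|y|^q$ and let $\rho\to0$. This gives $\int J(v(0)-v(y))K(y)\,dy\le0$, so $v$ is constant. Cutting $v$ off to zero in $B_R$ costs energy $CR^{n-sp}$ and saves measure $|B_R|$. For large $R$ this contradicts Lemma~\ref{lem:comp}.

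Suppose now that $u^{1/s}<r/(4R_0)$ in $B_r(z)$. Choose $x_0\in B_{r/4}(z)$ with $u(x_0)>0$. Given $x_i$, set $\rho_i=u(x_i)^{1/s}$ and apply the claim to $u_{x_i,\rho_i}$. We obtain $x_{i+1}$ with $|x_{i+1}-x_i|\le R_0\rho_i$ and $\rho_{i+1}\ge2\rho_i$. Since $R_0\sum_{l\le i}\rho_l\le2R_0\rho_i<r/2$, each ball $B_{R_0\rho_i}(x_i)$ lies in $B_r(z)$. The construction never stops, which is absurd. The estimate passes to limits.
\end{proof}

Consequently, if minimizers $u_j\to u\in\cG$ and $0\in\Gamma(u_j)$, then $0\in\Gamma(u)$. Moreover, $u_j$ vanishes for large $j$ on any compact subset of the interior of $\{u=0\}$.

\subsection{The free boundary condition}
\begin{Lemma}\label{lem:const}
If $\xi\ne0$ and $U_\xi\in\cG$, then $F(\xi)=1$.
\end{Lemma}
The proof is in Appendix~\ref{app:half}.

\begin{Lemma}\label{lem:oneside}
Let $u\in\cG$, $u\not\equiv0$, and $\xi\neq0$. Let $a\in(0,\infty)$ be either the least constant with $u\le aU_\xi$ in $\R^n$ or the greatest constant with $u\ge aU_\xi$ in $\R^n$. Then $F(a^{1/s}\xi)=1$.
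\end{Lemma}
\begin{proof}
Choose $x^j$ with $r_j=\xi\cdot x^j>0$ and $u(x^j)/r_j^s\to a$. Fix $x^0$ with $\xi\cdot x^0=1$ and set $z_j=x^j-r_jx^0\in\xi^\perp$. A subsequence of $u_{z_j,r_j}$ converges to some $v\in\cG$. The function $v$ lies on one side of $aU_\xi$ and touches it at $x^0$. Suppose that $v\le aU_\xi$; the other case is symmetric. By Theorem~\ref{thm:kkl} and \eqref{eq:half}, for all small $\rho$,
\[
\int_{B_\rho(x^0)^c}\big[J(a-v(y))-J(a-aU_\xi(y))\big]K(x^0-y)\,dy\le0.
\]
The integrand is nonnegative, so $v=aU_\xi$. Now apply Lemma~\ref{lem:const}.
\end{proof}

\begin{Corollary}\label{cor:fbc}
Let $u$ be a minimizer and $z\in\Gamma(u)$. Let $\varphi\in C^1$ satisfy $\varphi(z)=0$ and $\nabla\varphi(z)\ne0$. If $u\le\varphi_+^s$ near $z$, then $F(\nabla\varphi(z))\ge1$. If $u\ge\varphi_+^s$ near $z$, then $F(\nabla\varphi(z))\le1$.
\end{Corollary}
\begin{proof}
A limit of $u_{z,r}$ as $r\to0$ is a nonzero element of $\cG$ lying below, respectively above, $U_{\nabla\varphi(z)}$. Lemma~\ref{lem:oneside} applies with $a\le1$, respectively $a\ge1$.
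\end{proof}

\section{The linearized problem: a Hopf lemma and a Liouville theorem}\label{sec:lin}
\subsection{Subsolution pairs}
Set $H=\{x_n>0\}$, $B_r^+=B_r\cap H$, and $\gamma=1+s/2$. For $a\ge0$, the function
\[
G_a(t)=J(t_+^s-a^s)
\]
is nondecreasing and satisfies $|G_a(t)|\le|t-a|^{s(p-1)}$. For $x\in\overline H$ and $y\in H$, define
\[
k(x,y)=|y_n^s-x_n^s|^{p-2}y_n^{s-1}K(x-y)=\frac{G_{x_n}'(y_n)}{s(p-1)}K(x-y).
\]
Integrals against $k$ are taken over $y\in H$. Integrating first in $y_n$, we find
\begin{equation}\label{k1}
\int_{r<|y-x|<2r}k(x,y)\,dy\le Cr^{-1-s}.
\end{equation}
Directly from the definition,
\begin{equation}\label{k2}
k(x,y)\ge cr^{-n-1-s}\quad\text{for }x\in\overline{B_{r/4}^+},\ y\in B_{r/4}(re_n).
\end{equation}
For each $\rho>0$, the map
\begin{equation}\label{k3}
x\mapsto(1+|y|)^\gamma k(x,y)1_{\{|y-x|>\rho\}}\quad\text{is continuous from $\overline H$ to $L^1(H)$.}
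\end{equation}
Indeed, \eqref{k1} controls large $|y|$. Thin slabs around $\{y_n=0\}$ and $\{y_n=x_n\}$ contribute little, because $G_a(t)$ is continuous in $(a,t)$. Elsewhere $k$ is continuous.

By the \emph{tangent} of $\psi$ at $x$ we mean its Taylor polynomial of degree one. Contact is local and relative to $\overline H$.

\begin{Definition}\label{def:pair}
Let $v$ be upper semicontinuous on $\overline H$ and let $\phi$ be measurable, with $\phi\le v$ a.e.\ and $|v|+|\phi|\le C(1+|x|)^\gamma$. We call $(v,\phi)$ a \emph{subsolution pair} if, whenever $\psi\in C^2$ touches $v$ from above at $x$ with tangent $\ell$,
\[
\int(\phi-\ell)(y)k(x,y)\,dy\ge0\quad\text{if }x\in H,\qquad\partial_n\psi(x)\ge0\quad\text{if }x\in\partial H.
\]
A continuous function $\phi$ on $\overline H$ is a \emph{solution} if $(\phi,\phi)$ and $(-\phi,-\phi)$ are subsolution pairs.
\end{Definition}

Since $\phi-\ell\le C|y-x|^2$ near $x$, the positive part of the integrand is integrable by \eqref{k1}. The inequality thus forces absolute convergence. Subsolution pairs are preserved by positive multiples and by adding $a+b\cdot x'$. They are also preserved by composition with the maps
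\begin{equation}\label{eq:T}
T(y)=\lambda y+h,\qquad\lambda>0,\quad h_n=0.
\end{equation}

We shall verify the definition in the following way. Adding $|y-x|^4$ to $\psi$ makes the contact strict. If $x\in\partial H$, we assume for contradiction that $\partial_n\psi(x)<0$, and we also add $\eta y_n$, with $\eta>0$ so small that this inequality persists. We call the resulting test function \emph{prepared}. For a prepared test function it suffices to prove
\begin{equation}\label{star}
\int_{|y-x|>\rho}(\phi-\ell)k(x,y)\,dy\ge-C\rho^{1-s}\quad\text{for all small }\rho.
\end{equation}
For $x\in H$, we then let $\rho\to0$. For $x\in\partial H$, we have $\phi-\ell\le C|y-x|^2-\eta y_n$ near $x$. By \eqref{k1} and \eqref{k2}, the left side of \eqref{star} then tends to $-\infty$, which is the desired contradiction.

\begin{Lemma}\label{lem:limit}
Let $\psi\in C^2$, $H\ni x^j\to x$, and $c_j\to0$. Let $\ell_j$ be the tangent of $\psi+c_j$ at $x^j$. Suppose that $|\phi_j|\le C(1+|y|)^\gamma$, that $\phi_j\to\phi$ weakly-$*$ in $L^\infty_{loc}$, and that $\phi_j\le\psi+c_j$ a.e.\ in a fixed neighborhood of $x$. If $\int(\phi_j-\ell_j)k(x^j,y)\,dy\ge0$ for all $j$, then \eqref{star} holds.
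\end{Lemma}
\begin{proof}
By \eqref{k1}, the integral over $B_\rho(x^j)$ is at most $C\rho^{1-s}$. The remaining integral converges by \eqref{k3}.
\end{proof}

\begin{Lemma}[Stability]\label{lem:stab}
Let $(v_j,\phi_j)$ be subsolution pairs with a uniform growth bound, and let $\phi_j\to\phi$ weakly-$*$. Set $v(x)=\limsup_{j\to\infty,\,y\to x}v_j(y)$. Then $(v,\phi)$ is a subsolution pair.
\end{Lemma}
\begin{proof}
Let $\psi$ be a prepared test function for $v$ at $x$. Along a subsequence, $\psi+c_j$ touches $v_j$ from above at $x^j\to x$, on a fixed neighborhood, with $c_j\to0$. For large $j$ we have $x^j\in H$, since $\partial_n\psi(x)<0$ if $x\in\partial H$. Lemma~\ref{lem:limit} gives \eqref{star}.
\end{proof}

\subsection{A Hopf lemma}
\begin{Lemma}[Hopf lemma]\label{lem:hopf}
Let $(v,\phi)$ be a subsolution pair with $v(0)=0$ and $v(x',0)\le M_0|x'|^2$ near $0$. Then there are $a,M$ such that
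\begin{equation}\label{eq:lip}
v\le ax_n+M|x'|^2\quad\text{near }0.
\end{equation}
Moreover,
\begin{equation}\label{eq:hopf}
\liminf_{r\to0}\frac1{r|B_{r/4}|}\int_{B_{r/4}(re_n)}\phi\ge0.
\end{equation}
\end{Lemma}
\begin{proof}
\textbf{Step 1.} Let the hypothesis hold for $|x'|\le r_0$, and let $S$ be the maximum of $v$ on $\overline{B_{r_0}^+}$. Fix $M\ge M_0$ with $M(r_0/8)^2>S$, and take $a>8S/r_0$. Suppose that $v-ay_n-M|y'|^2$ has a positive maximum $m$ on $\overline{B_{r_0}^+}$. Then $m\le S$, and the maximum is attained at some $x\in B_{r_0/4}^+$.

Let $\ell$ be the tangent of $M|y'|^2+m$ at $x$. In $B_{r_0/2}(x)$ we have $\phi-ay_n-\ell\le M|y-x|^2$. Elsewhere, $\phi-\ell\le C(1+|y|)^\gamma$. By \eqref{k1} and \eqref{k2},
\[
0\le\int(\phi-ay_n-\ell)k\le C-a\int_{B_{r_0/4}(r_0e_n)}y_nk\le C-ca,
\]
with $c,C>0$ independent of $a$. This fails for large $a$, and \eqref{eq:lip} follows.

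\step2 Let $a^*$ be the infimum of all $a$ for which \eqref{eq:lip} holds with some $M$. The boundary condition gives $a^*\ge0$. Suppose that, for some $\kappa>0$, the mean of $\phi$ over $B_{r/4}(re_n)$ is at most $-\kappa r$ for arbitrarily small $r$. Set $\lambda=c_1\kappa$, with $c_1>0$ a small structural constant. Choose $a<a^*+\lambda/2$, $M$, and $r_0$ so that \eqref{eq:lip} holds on $\overline{B_{r_0}^+}$.

Let $\theta(y)=(4|y|^2-y_n)\chi(y)$, where $0\le\chi\in C_c^\infty(B_1)$ and $\chi=1$ in $B_{1/4}$. On $\overline H$, the function $\theta$ is negative only within $B_{1/4}^+$. We claim that, for a small $r$ as above,
\begin{equation}\label{eq:improve}
v-ay_n\le M|y'|^2+\lambda r\theta(y/r)\quad\text{on }\overline{B_{r_0}^+}.
\end{equation}
Otherwise, for some $0<m\le C\lambda r$, the function $\psi=M|y'|^2+\lambda r\theta(y/r)+m$ lies above $v-ay_n$ on this set and touches it at some $x\in B_{r/4}^+$. Let $\ell$ be its tangent at $x$. Then
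\[
\int_{B_{r_0}}(\psi-\phi+ay_n)k\le\int_{B_{r_0}}(\psi-\ell)k+\int_{B_{r_0}^c}(\phi-ay_n-\ell)k.
\]
The integrand on the left is nonnegative, and $\psi+ay_n\ge0$ on $B_{r/4}(re_n)$. By \eqref{k2}, the left side is at least $c\kappa r^{-s}$. On the other hand,
\[
\psi-\ell\le M|y-x|^2+C\lambda\min\{|y-x|^2/r,|y-x|\}.
\]
By \eqref{k1}, the right side is at most $C\lambda r^{-s}+C'$, where $C$ is structural and $C'$ is independent of $r$. This is impossible if $c_1$ and then $r$ are small. Thus \eqref{eq:improve} holds.

Near $0$, \eqref{eq:improve} gives $v\le(a-\lambda/2)y_n+M'|y'|^2$, contrary to the definition of $a^*$.
\end{proof}

\subsection{Sums and compactness}
\begin{Lemma}\label{lem:sum}
If $(v_1,\phi_1)$ and $(v_2,\phi_2)$ are subsolution pairs, so is $(v_1+v_2,\phi_1+\phi_2)$.
\end{Lemma}
\begin{proof}
Let $\psi$ be a prepared test function for $v_1+v_2$ at $x$.

\step1 Suppose that $x\in H$. For $\zeta,y\in H$ there is a unique map \eqref{eq:T} sending $y$ to $\zeta$. With its parameters, set $P(\zeta,y)=|\lambda-1|^2+|h|^2$. This function is smooth and vanishes only on the diagonal. For each fixed $T$, $P(Ty,y)$ is independent of $y$. Maximize
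\[
v_1(\zeta)+v_2(y)-\psi(y)-jP(\zeta,y)
\]
over $\zeta,y$ in a small closed ball about $x$. The maximizers $(\zeta^j,x^j)$ tend to $(x,x)$, and $c_j=v_1(\zeta^j)+v_2(x^j)-\psi(x^j)\to0$. Let $T_j$ send $x^j$ to $\zeta^j$. Then $T_j\to\mathrm{id}$, and $v_1\circ T_j+v_2\le\psi+c_j$ in a fixed neighborhood of $x$.

Up to additive constants, $v_1\circ T_j$ and $v_2$ are touched from above at $x^j$ by
\[
jP(T_jy,x^j)\qquad\text{and}\qquad\psi(y)+jP(T_jx^j,y),
\]
respectively. The gradients of the two penalty terms cancel at $x^j$. Hence the two tangents add up to the tangent $\ell_j$ of $\psi+c_j$. Adding the two inequalities gives
\[
\int(\phi_1\circ T_j+\phi_2-\ell_j)k(x^j,y)\,dy\ge0,
\]
and Lemma~\ref{lem:limit} yields \eqref{star}.

\step2 Suppose that $x\in\partial H$. Maximize
\[
v_1(y+h)+v_2(y)-\psi(y)-j|h|^2
\]
over $y\in\overline H$ near $x$ and small $h$ with $h_n=0$. The maximizers satisfy $(x^j,h^j)\to(x,0)$. The function $\psi+c_j$ touches $v_1(\cdot+h^j)+v_2$ from above at $x^j$, with $c_j\to0$. If $x^j\in H$ infinitely often, Step~1 and Lemma~\ref{lem:limit} give \eqref{star}.

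Otherwise fix $j$ with $x^j\in\partial H$ and $\partial_n\psi(x^j)<0$. Up to constants, the restrictions of $v_1(\cdot+h^j)$ and $v_2$ to $\partial H$ are touched from above at $x^j$ by
\[
j|y-x^j+h^j|^2\qquad\text{and}\qquad\psi(y)+j|x^j+h^j-y|^2.
\]
Their tangents $\ell_1(y')$ and $\ell_2(y')$ add up to the tangent of $(\psi+c_j)|_{\partial H}$. Apply \eqref{eq:hopf} at $x^j$ to the two pairs, after subtracting $\ell_1$ and $\ell_2$, and add the results. This contradicts the bound
\[
\phi_1(y+h^j)+\phi_2(y)-\ell_1-\ell_2\le\partial_n\psi(x^j)y_n+C|y-x^j|^2.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:agree}
If $(\overline\phi,\phi)$ and $(-\underline\phi,-\phi)$ are subsolution pairs, then $\overline\phi\le\underline\phi$ on $\overline H$.
\end{Lemma}
\begin{proof}
Set $v=\overline\phi-\underline\phi$. By Lemma~\ref{lem:sum}, $(v,0)$ is a subsolution pair. Suppose that $v(x^0)>0$. Since $\gamma<2$, the function $v-|y-x^0|^2+\eta y_n$ attains its maximum at some $x$. For small $\eta>0$ we have $v(x)\ge v(x^0)-\eta^2/4>0$. The test function has normal derivative $-2x_n^0-\eta<0$ on $\partial H$, so $x\in H$.

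Its tangent $\ell$ satisfies $\ell(x)>0$ and $\int\ell k\le0$, with absolute convergence. In particular, $\int k<\infty$. By evenness and homogeneity, there is a vector $b$ with
\[
\int_{\R^{n-1}}(z',t)K(z',t)\,dz'=b\,t|t|^{-1-sp}.
\]
Therefore
\[
\int(y-x)k(x,y)\,dy=b\,x_n^{-s}\int_0^\infty|t^s-1|^{p-2}t^{s-1}\frac{t-1}{|t-1|^{1+sp}}\,dt=0,
\]
because the substitution $t\mapsto1/t$ reverses the sign of the last integral. Thus $\int\ell k=\ell(x)\int k>0$, a contradiction.
\end{proof}

\begin{Corollary}\label{cor:comp}
Solutions form a vector space. A sequence of solutions with $|\phi_j|\le C(1+|x|)^\gamma$ has a subsequence converging locally uniformly on $\overline H$ to a solution.
\end{Corollary}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:sum}. For the second, pass to a weak-$*$ limit. By Lemmas~\ref{lem:stab} and~\ref{lem:agree}, the upper and lower half-relaxed limits coincide.
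\end{proof}

\subsection{A Liouville theorem}
\begin{Theorem}[Liouville theorem]\label{thm:liou}
If $\phi$ is a solution and $|\phi(te_n)|\le C(1+t)$ for $t\ge0$, then $\phi(x)=a+b\cdot x'$.
\end{Theorem}
\begin{proof}
\textbf{Step 1.} Fix $\sigma\in\{\gamma,\gamma-1\}$. For $h_n=0$, set
\[
\Delta_h\phi=\phi(\cdot+h)-\phi,\qquad N(\phi,R)=\sup_{r\ge R}r^{-\sigma}\|\phi\|_{L^\infty(B_r^+)}.
\]
We claim that every solution with $N(\phi,R)<\infty$ satisfies
\begin{equation}\label{eq:tang}
N(\Delta_h\phi,R)\le C\frac{|h|}RN(\phi,R)\quad\text{for }|h|\le R.
\end{equation}
By scaling, take $R=1$. If the claim fails, there are $\phi_j,h_j$ with $N(\Delta_{h_j}\phi_j,1)=1$ and $|h_j|N(\phi_j,1)\to0$. Choose $r_j\ge1$ so that the solutions
\[
D_j(x)=r_j^{-\sigma}(\Delta_{h_j}\phi_j)(r_jx)
\]
satisfy $\|D_j\|_{L^\infty(B_1^+)}\ge1/2$. They also satisfy $|D_j|\le(1+|x|)^\sigma$. For $\zeta\in C_c^\infty(H)$, moving the difference onto $\zeta$ gives
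\[
\Big|\int D_j\zeta\Big|\le C_\zeta|h_j|N(\phi_j,1)\to0.
\]
By Corollary~\ref{cor:comp}, $D_j\to0$ locally uniformly on $\overline H$, a contradiction.

Apply \eqref{eq:tang} with $\sigma=\gamma$ and then with $\sigma=\gamma-1$. For fixed $h,h'$ and large $R$,
\[
\|\Delta_h\phi\|_{L^\infty(B_R^+)}\le CR^{\gamma-1},\qquad\|\Delta_{h'}\Delta_h\phi\|_{L^\infty(B_R^+)}\le CR^{\gamma-2}.
\]
The second differences thus vanish, and $\phi=\phi_0(x_n)+b(x_n)\cdot x'$.

\step2 We show that a solution $w(x_n)$ with at most linear growth is constant. Assume $w(0)=0$. By \eqref{eq:lip} applied to $\pm w$, we have $|w(t)|\le Ct$ for all $t>0$. Suppose that $a=\sup_{t>0}w(t)/t>0$, and choose $t_j$ with $w(t_j)/t_j\to a$. A subsequence of $w(t_j\,\cdot)/t_j$ converges to a solution $w_\infty\le ax_n$, with equality at $e_n$. The interior inequality at $e_n$ gives $w_\infty=ax_n$. But $-ax_n$ violates the boundary condition. Hence $w\le0$, and likewise $w\ge0$.

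Step~2 applies to $b_i=\Delta_{e_i}\phi$ for $i<n$. It then applies to $\phi_0=\phi-b\cdot x'$.
\end{proof}

\section{Improvement of flatness}\label{sec:flat}
\subsection{Compactness of the rescaled errors}
\begin{Proposition}\label{prop:lin}
Assume $F(e_n)=1$ and $\nabla F(e_n)=e_n$. Let $\e_j\to0$, $\xi_j\to e_n$, $F(\xi_j)=1$, and $R_j=\e_j^{-2/s}$. Let $u_j$ be a minimizer in $B_{8R_j}$ with $0\in\Gamma(u_j)$ and
\begin{equation}\label{eq:trap}
\big(\xi_j\cdot x-C_0\e_j(1+|x|)^\gamma\big)_+\le u_j^{1/s}\le\big(\xi_j\cdot x+C_0\e_j(1+|x|)^\gamma\big)_+\quad\text{in }B_{4R_j}.
\end{equation}
On $P_j=\overline{\{u_j>0\}}\cap B_{4R_j}$, define
\[
\phi_j=\frac{u_j^{1/s}-\xi_j\cdot x}{\e_j}.
\]
Then, along a subsequence, there is a solution $\phi$ such that $\phi_j(x^j)\to\phi(x)$ whenever $P_j\ni x^j\to x$.
\end{Proposition}
\begin{proof}
By \eqref{eq:trap}, $|\phi_j|\le C_0(1+|x|)^\gamma$. The sets $P_j$ converge locally to $\overline H$ and eventually contain any compact subset of $H$. Pass to a weak-$*$ limit $\phi$, and let $\overline\phi\ge\underline\phi$ be the half-relaxed limits on $\overline H$, taken along points of $P_j$. By Lemma~\ref{lem:agree}, it suffices to show that $(\overline\phi,\phi)$ and $(-\underline\phi,-\phi)$ are subsolution pairs.

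\step1 Let $\varphi_j=\xi_j\cdot y+\e_j\psi_j$, where $\psi_j$ is bounded in $C^1$ on a fixed ball $B$. If $u_j^{1/s}\le\varphi_j$ on $P_j\cap B$, then clearly $u_j\le(\varphi_j)_+^s$ in $B$.

If $u_j^{1/s}\ge\varphi_j$ on $P_j\cap B$, then $u_j\ge(\varphi_j)_+^s$ in any smaller concentric ball, for large $j$. Indeed, suppose that $y\notin P_j$ and $\varphi_j(y)>0$. By \eqref{eq:trap}, the ray from $y$ in the direction $e_n$ meets $P_j$ within distance $C\e_j$. At the first such point, $u_j=0$ and $\varphi_j>0$, which is impossible.

With this observation, the arguments for the two pairs are symmetric. We treat $(\overline\phi,\phi)$.

\step2 Let $\psi$ be a prepared test function for $\overline\phi$ at $x$. Along a subsequence there are $c_j\to0$ and $P_j\ni x^j\to x$ such that, with $\varphi_j=\xi_j\cdot y+\e_j(\psi+c_j)$,
\[
u_j\le(\varphi_j)_+^s\ \text{ in a fixed ball about }x,\qquad a_j:=u_j(x^j)^{1/s}=\varphi_j(x^j).
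\]
If $a_j=0$ infinitely often, then $x\in\partial H$, and Corollary~\ref{cor:fbc} gives $F(\xi_j+\e_j\nabla\psi(x^j))\ge1$. Hence $\partial_n\psi(x)\ge0$, which is excluded for a prepared test function. So $a_j>0$ for large $j$, and $a_j\to x_n$.

Let $\ell_j$ be the tangent of $\psi+c_j$ at $x^j$. Set $L_j=\xi_j\cdot y+\e_j\ell_j$ and $G_j=G_{a_j}$. For small fixed $\rho$, let $f_j=\varphi_j$ in $B_\rho(x^j)$ and $f_j=u_j^{1/s}$ elsewhere. Theorem~\ref{thm:kkl} applies in a smaller ball, and monotonicity lets us enlarge that ball to $B_\rho(x^j)$. Subtracting \eqref{eq:half}, we obtain
\begin{equation}\label{eq:nonlin}
\int_{\R^n}\big[G_j(f_j(y))-G_j(L_j(y))\big]K(x^j-y)\,dy\ge0.
\end{equation}

\step3 For an interval $I=[t_1,t_2]$ and $\tau>0$, monotonicity gives
\begin{equation}\label{eq:layer}
\int_I\big[G_j(t+\tau)-G_j(t-\tau)\big]\,dt\le2\tau\big[G_j(t_2+\tau)-G_j(t_1-\tau)\big].
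\end{equation}
Suppose that $(L_j-\tau)_+\le(f_j)_+\le(L_j+\tau)_+$ on the annulus $r<|y-x^j|<2r$, with $\tau\le Cr$. Slice the annulus by the level sets of $L_j$ and use $|G_j(t)|\le|t-a_j|^{s(p-1)}$. By \eqref{eq:layer}, the absolute contribution of the annulus to \eqref{eq:nonlin} is at most
\[
Cr^{-n-sp}\,r^{n-1}\,\tau\,r^{s(p-1)}=C\tau r^{-1-s}.
\]
Inside $B_\rho(x^j)$ we may take $\tau=C\e_jr^2$. For $1\le r\le R_j$ we may take $\tau=C\e_jr^\gamma\le Cr$. By \eqref{eq:growth}, the region $|y-x^j|>R_j$ contributes at most $CR_j^{-s}=C\e_j^2$. Hence, for fixed large $R$,
\begin{equation}\label{eq:middle}
\frac1{\e_j}\int_{\rho<|y-x^j|<R}\big[G_j(u_j^{1/s})-G_j(L_j)\big]K(x^j-y)\,dy\ge-C\big(\rho^{1-s}+R^{-s/2}+\e_j\big).
\end{equation}

\step4 We let $j\to\infty$ in \eqref{eq:middle}. Fix a small $\eta>0$.
\begin{itemize}
\item By \eqref{eq:layer}, the slabs $\{|y_n|<\eta\}$ and $\{|y_n-x_n|<\eta\}$ contribute at most a constant times the oscillation of $G_j$ on intervals of length $C\eta$. This tends to zero with $\eta$, uniformly for large $j$.
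\item On $\{y_n\le-\eta\}$, the integrand vanishes for large $j$.
\item On the remaining set, $u_j^{1/s}-L_j=\e_j(\phi_j-\ell_j)$, and $G_j'\to G_{x_n}'$ uniformly near the relevant values.
\end{itemize}
The left side of \eqref{eq:middle} therefore converges to
\[
s(p-1)\int_{\rho<|y-x|<R}(\phi-\ell)k(x,y)\,dy.
\]
Letting $R\to\infty$ proves \eqref{star}.
\end{proof}

\subsection{Decay of the flatness}
Since $t=t_+-(-t)_+$, any two vectors satisfy
\begin{equation}\label{eq:drift}
|\xi-\xi'|\le\frac2r\sup_{y\in B_r}\big|(\xi\cdot y)_+-(\xi'\cdot y)_+\big|.
\end{equation}

\begin{Proposition}\label{prop:decay}
There exist $\alpha,\rho_0\in(0,1)$ with the following property. Let $u$ be a minimizer in $B_1$ with $0\in\Gamma(u)$, and let $0<\rho\le\rho_0$. If $\beta(0,r)\le r^\alpha$ for $\rho\le r\le1$, then the same bound holds for $\rho/2\le r\le\rho$.
\end{Proposition}
\begin{proof}
Otherwise there are counterexamples with $\alpha_j\to0$ and $\e_j:=\rho_j^{\alpha_j}\to0$. Rescale them by $\rho_j$. We obtain minimizers $u_j$ in balls of radius $\e_j^{-1/\alpha_j}$, whose flatness $\beta_j$ at $0$ satisfies
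\[
\beta_j(r)\le\e_jr^{\alpha_j}\quad\text{for }1\le r\le\e_j^{-1/\alpha_j},\qquad\sup_{1/2\le r\le1}\beta_j(r)>\e_j/2.
\]
Let $\xi_{j,i}$ realize $\beta_j(2^i)$, and set $\xi_j=\xi_{j,0}$. By \eqref{eq:drift},
\begin{equation}\label{eq:xi}
|\xi_{j,i}-\xi_j|\le C\e_j\,i\,2^{i\alpha_j}.
\end{equation}
This gives \eqref{eq:trap} for large $j$, on a ball much larger than is required there.

We may assume that $\xi_j\to\xi$. By Euler's identity, $\xi\cdot\nabla F(\xi)=1$. Choose a linear map $S$ sending $e_n^\perp$ onto $\xi^\perp$ and $e_n$ to $\nabla F(\xi)$. The functions $u_j\circ S$ are minimizers for the kernel $|\det S|K(Sz)$. By \eqref{eq:F}, this kernel corresponds to the function $F(S^{-T}\cdot)$. In the new coordinates we thus have $\xi=e_n$ and $\nabla F(e_n)=e_n$, and all bounds change only by fixed factors. Proposition~\ref{prop:lin} provides a limiting solution $\phi$, with $\phi(0)=0$.

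Fix $t\ge1$, and choose $i$ with $2^i$ comparable to $t$ so that $te_n$ lies in the set where $\xi_{j,i}$ is used. Since $F(\xi_{j,i})=F(\xi_j)$, \eqref{eq:xi} gives $(\xi_{j,i}-\xi_j)\cdot e_n=o(\e_j)$. Hence
\[
|\phi_j(te_n)|\le C2^{i(1+\alpha_j)}+o(1),\qquad\text{and so}\qquad|\phi(te_n)|\le Ct.
\]
By Theorem~\ref{thm:liou}, $\phi=b\cdot x$ with $b_n=0$.

Set $\xi_j'=\xi_j+\e_jb$. Then $F(\xi_j')=1+o(\e_j)$. By Step~1 in the proof of Proposition~\ref{prop:lin}, on every fixed ball,
\[
\big(\xi_j'\cdot x-o(\e_j)\big)_+\le u_j^{1/s}\le\big(\xi_j'\cdot x+o(\e_j)\big)_+.
\]
Using $\xi_j'/F(\xi_j')$ in \eqref{eq:flat}, we get $\beta_j(r)=o(\e_j)$ uniformly for $1/2\le r\le1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $\xi$ realize $\beta(0,2)$, and let $z\in\Gamma(u)\cap B_1$. Then $|\xi\cdot z|\le2\e_0$, so $\beta(z,r)\le4\e_0/r$ for $r\le1$. If $4\e_0\le\rho_0^{1+\alpha}$, Proposition~\ref{prop:decay} can be iterated, and
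\[
\beta(z,r)\le r^\alpha\quad\text{for all }0<r\le1.
\]
By \eqref{eq:drift}, the vectors realizing $\beta(z,r)$ converge at rate $Cr^\alpha$ to a vector $\xi(z)$. This proves \eqref{eq:expansion}. For $z,z'\in\Gamma(u)\cap B_1$, \eqref{eq:expansion} and \eqref{eq:drift} imply
\begin{equation}\label{eq:whitney}
|\xi(z)\cdot(z'-z)|\le C|z-z'|^{1+\alpha},\qquad|\xi(z)-\xi(z')|\le C|z-z'|^\alpha.
\end{equation}
Also, $|\xi(z)-\xi|\le C(r^\alpha+\e_0/r)$ for every $r\le1$. This is as small as we wish once $\e_0$ is small.

Consider a line parallel to $\xi$ that meets $B_{3/4}$. By \eqref{eq:flat}, it meets $\Gamma(u)\cap B_1$, and any two points of intersection are within $C\e_0$ of each other. By \eqref{eq:whitney}, they coincide. Thus $\Gamma(u)$ is a graph, with $\{u>0\}$ on one side. The $C^{1,\alpha}$ bound follows from \eqref{eq:whitney}.
\end{proof}

\section{The singular set and proof of the main result}\label{sec:sing}
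For $h\in\R^n$, let $g_h$ denote the function \eqref{eq:g} with $w=u(\cdot+h)$.

\subsection{The second variation}
\begin{Lemma}\label{lem:second}
Let $u$ be a minimizer in $B_8$ with $0\in\Gamma(u)$. For $|e|=1$ and small $t>0$,
\[
\iint_{B_1\times B_1}g_{te}\,d\mu\le Ct^2.
\]
\end{Lemma}
\begin{proof}
Take $X\in C_c^\infty(B_2;\R^n)$ with $X=-e$ in $B_{3/2}$, so that $u^t=u(\cdot+te)$ in $B_1$. The function $t\mapsto\cJ[u^t,u]$ has a minimum at $0$. Lemma~\ref{lem:var} therefore gives $\cJ[u^t,u]\le Ct^2$. The measure term is additive under taking maxima and minima. By \eqref{eq:lattice},
\[
0\le\cJ[u\vee u^t,u]+\cJ[u\wedge u^t,u]\le\cJ[u^t,u]-2\iint_{B_1\times B_1}g_{te}\,d\mu.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:gain}
There exist $R\ge4$, $\kappa\in(0,1)$, and a finite set $E\subset\mathbb S^{n-1}$ with the following property. If $u$ is a minimizer in $B_R$, $0\in\Gamma(u)$, and $\beta(0,1)>\e_0$, then
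\[
\sum_{e\in E}\iint_{\{x,y\in B_{R/2},\ |x-y|\ge\kappa\}}g_{te}\,d\mu\ge\kappa t^2\quad\text{for all }0<t\le\kappa.
\]
\end{Lemma}
\begin{proof}
Suppose that the assertion fails for $R=j$, $\kappa=1/j$, and $E$ equal to the first $j$ terms of a dense sequence in $\mathbb S^{n-1}$. Let $u_j$ and $t_j\le1/j$ be the corresponding counterexamples. We may assume that $u_j\to u\in\cG$, with $0\in\Gamma(u)$.

\step1 Let $e$ be a term of the dense sequence. We claim that $u$ is either nondecreasing on all lines with direction $e$ or nonincreasing on all of them.

Otherwise there are two segments with direction $e$ such that $u$ has a net increase along the first and a net decrease along the second. By the intermediate value theorem, we may shorten them so that the ranges of $u$ on the two segments are disjoint. Let $Q_1,Q_2$ be thin cylinders having these segments as axes. For large $j$,
\[
c\le|u_j(x)-u_j(y)|\le C,\qquad c\le|x-y|\le C\qquad\text{on }Q_1\times Q_2.
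\]
Set $D_j=u_j(\cdot+t_je)-u_j$. The integral of $D_j$ over $Q_i$ is the difference of the integrals of $u_j$ over two slabs of thickness $t_j$ at the ends of $Q_i$. Hence
\[
\int_{Q_1}(D_j)_+\ge ct_j,\qquad\int_{Q_2}(D_j)_-\ge ct_j.
\]
Since $D_j\to0$ locally uniformly, \eqref{eq:g} gives $g_{t_je}(x,y)\ge c(D_j)_+(x)(D_j)_-(y)$ on $Q_1\times Q_2$. Therefore $\iint_{Q_1\times Q_2}g_{t_je}\,d\mu\ge ct_j^2$, contrary to the choice of $u_j$.

\step2 The vectors along which $u$ is nondecreasing form a closed convex cone $\mathcal C$. By Step~1, $\mathcal C\cup(-\mathcal C)=\R^n$. As $u$ is not constant, $\mathcal C$ is a half-space. Thus $u(x)=f(x\cdot\nu)$ for a unit vector $\nu$ and a nondecreasing $f$ with $f(0)=0$.

By \eqref{eq:growth} and Lemma~\ref{lem:nondeg}, $cU_\nu\le u\le CU_\nu$. By Lemma~\ref{lem:oneside}, the best constants in these two inequalities coincide, and $u=U_\xi$ with $F(\xi)=1$. Uniform convergence and nondegeneracy now imply that the flatness of $u_j$ in $B_1$ tends to zero. This contradicts $\beta(0,1)>\e_0$.
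\end{proof}

\subsection{Counting the nonflat balls}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Sigma$ be the set of $z\in\Gamma(u)$ such that $\beta(z,r)>\e_0$ for every ball $B_r(z)\subset\Omega$. By Theorem~\ref{thm:flat}, $\Sigma$ is relatively closed, and $\Gamma(u)$ is a $C^{1,\alpha}$ graph near every other point. Let $x\in\{u>0\}$ be close to such a point, and let $z'$ be a nearest free boundary point to $x$. Then $x-z'=d(x)\nu(z')$ and $\xi(z')=\nu(z')/F(\nu(z'))$, where $\nu$ is the inward normal. So \eqref{eq:expansion} gives the limit in (i).

For (ii) and (iii), we may assume by scaling that $u$ is a minimizer in $B_8$ and $0\in\Gamma(u)$. It suffices to work in $B_{1/2}$. Let $R,\kappa,E$ be as in Lemma~\ref{lem:gain}. Set $r_j=(\kappa/R)^j$, and fix $j_0$ with $Rr_{j_0}\le1/2$. For $j\ge j_0$, define
\[
S_j=\{z\in\Gamma(u)\cap B_{1/2}:\beta(z,r_j)>\e_0\}.
\]
Let $Z_j$ be a maximal $Rr_j$-separated subset of $S_j$, with $N_j$ elements. The sets
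\[
A_{j,z}=\{(x,y):x,y\in B_{Rr_j/2}(z),\ |x-y|\ge\kappa r_j\},\qquad j\ge j_0,\ z\in Z_j,
\]
lie in $B_1\times B_1$. They are pairwise disjoint, since $\kappa r_j\le|x-y|<\kappa r_{j-1}$ on $A_{j,z}$. Applying Lemma~\ref{lem:gain} to $u_{z,r_j}$ gives
\[
\sum_{e\in E}\iint_{A_{j,z}}g_{te}\,d\mu\ge\kappa r_j^{n-2}t^2\quad\text{for }0<t\le\kappa r_j.
\]
Sum over finitely many $j$, take $t$ small, and apply Lemma~\ref{lem:second}. We obtain
\begin{equation}\label{eq:packing}
\sum_{j\ge j_0}N_jr_j^{n-2}\le C.
\end{equation}

For each $j\ge j_0$, the set $\Sigma\cap B_{1/2}\subset S_j$ is covered by $N_j$ balls of radius $Rr_j$. By \eqref{eq:packing}, $N_jr_j^{n-2}\to0$. This proves (ii).

The set $S_j\setminus S_{j+1}$ is covered by at most $CN_j$ balls of radius $r_{j+1}/4$ with centers in that set. By Theorem~\ref{thm:flat}, the free boundary has measure at most $Cr_j^{n-1}$ in each of them. Similarly, $(\Gamma(u)\cap B_{1/2})\setminus S_{j_0}$ has measure at most $C$. The remaining points lie in $\bigcap_jS_j$, which is $\cH^{n-2}$-null by the covering above. Therefore
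\[
\cH^{n-1}(\Gamma(u)\cap B_{1/2})\le C+C\sum_{j\ge j_0}N_jr_j^{n-1}\le C.
\]
This proves (iii).
\end{proof}

\appendix
\section{Proofs of two auxiliary lemmas}\label{app}
\subsection{Minimality of limits}\label{app:comp}
\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Let $u_j\to u$ be as in the definition of $\cG$. By Lemma~\ref{lem:tail}, the sequence is bounded in $W^{s,p}_{loc}$. By \eqref{eq:growth}, its tails are uniformly small. Write $\langle w,\zeta\rangle=\iint J(\delta w)\,\delta\zeta\,d\mu$. Decreasing $u_j$ does not increase the measure term, so $\langle u_j,\zeta\rangle\le0$ for compactly supported $\zeta\ge0$.

Let $0\le\chi\in C_c^\infty(B_R)$, $\zeta_j=\chi(u_j-u)$, and $\eta_j=\|u_j-u\|_{L^\infty(B_R)}$. Since $\zeta_j+\eta_j\chi\ge0$,
\[
\langle u_j,\zeta_j\rangle\le-\eta_j\langle u_j,\chi\rangle\to0.
\]
Also $\langle u,\zeta_j\rangle\to0$, by weak convergence. Subtract these two relations. The pairs outside $B_R\times B_R$, and the term containing $\delta\chi$, contribute $O(\eta_j)$. Hence
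\[
\iint_{B_R\times B_R}\chi(x)\big(J(\delta u_j)-J(\delta u)\big)(\delta u_j-\delta u)\,d\mu\to0.
\]
The standard monotonicity inequalities for $J$ give $u_j\to u$ strongly in $W^{s,p}_{loc}$.

Given $v$, choose a ball $B$ containing the support of $v-u$, and a cutoff $\chi$ equal to $1$ on $B$. Set $v_j=u_j+(v-u)+\chi(u-u_j)$. The energy term of $\cJ[v_j,u_j]$ converges to that of $\cJ[v,u]$. Since $v_j=v$ in $B$, Fatou's lemma gives
\[
0\le\limsup_j\cJ[v_j,u_j]\le\cJ[v,u]+|\{\chi\ne0\}\setminus B|.
\]
The last term can be made arbitrarily small.
\end{proof}

\subsection{The constant in the free boundary condition}\label{app:half}
Let $U(a)=a_+^s$ on $\R$. Fix $X\in C_c^\infty((-2,2))$ with $X=1$ near $0$. Set $U^t=U\circ(\mathrm{id}+tX)^{-1}$ and
\[
e(t)=\iint_{\R^2}\frac{|\delta U^t|^p-|\delta U|^p}{|a-b|^{1+sp}}\,da\,db.
\]
By Lemma~\ref{lem:var}, $e$ is differentiable at $0$. For small $t>0$, the function $U^t-U$ vanishes on $(-\infty,0]$, and $U$ is a weak solution in $(0,\infty)$. We may therefore subtract $pJ(\delta U)\,\delta(U^t-U)$ from the numerator without changing $e(t)$. The new numerator is nonnegative, and it equals $(p-1)|\delta U|^p$ on $(0,t)^2$. By scaling, $e(t)\ge ct$. We define
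\[
c_*=\frac{sp}2e'(0)>0.
\]

For a unit vector $\nu$, set $\omega(\nu)=\int_{\nu^\perp}K(\nu+z)\,dz$. Then
\[
\int_{\nu^\perp}K(a\nu+z)\,dz=\omega(\nu)|a|^{-1-sp},\qquad F(\xi)^{sp}=e'(0)\,|\xi|^{sp}\,\omega(\xi/|\xi|).
\]
Writing $\omega$ as an integral over $\R^{n-1}$, by means of a rotation depending smoothly on $\nu$, shows that $F$ is $C^1$.

\begin{proof}[Proof of Lemma~\ref{lem:const}]
Choose coordinates with $\xi=|\xi|e_n$, and fix a small $t$ of either sign. Set $w=|\xi|^s(U^t-U)$ and
\[
v_R(x)=U_\xi(x)+\chi_R(x')w(x_n).
\]
Here $0\le\chi_R\le1$ is $1$-Lipschitz, equals $1$ in $B_R'\subset\R^{n-1}$, and vanishes outside $B_{R+1}'$. With $z'=y'-x'$,
\[
\big||\delta v_R|^p-|\delta U_\xi|^p\big|\le C\big(|\delta U_\xi|^{p-1}m+m^p\big),
\]
where
\[
m=|w(x_n)-w(y_n)|+\big(|w(x_n)|+|w(y_n)|\big)\min\{1,|z'|\}.
\]
This bound is integrable against $K$ in the variables $(x_n,y_n,z')$. Indeed, $U\in C^s\cap W^{s,p}_{loc}$, and $w\in W^{s,p}\cap L^\infty$ has compact support.

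For fixed $z'$, the integrand vanishes unless $x'$ or $y'$ lies in $B_{R+1}'$. Among these $x'$, all but a set of measure $o(R^{n-1})$ have both $x',y'\in B_R'$. Dominated convergence and Lemma~\ref{lem:comp} give
\[
0\le\lim_{R\to\infty}\frac{\cJ[v_R,U_\xi]}{|B_R'|}=|\xi|^{sp}\omega(e_n)e(t)-t.
\]
The right side vanishes at $t=0$, so its derivative vanishes there. This means that $F(\xi)=1$.
\end{proof}

\end{document}
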